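# The Hopf dichotomy and the Krieger type for Bernoulli actions of arbitrary countable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Björklund, Kosloff and Vaes proved weak mixing for Bernoulli actions of nonamenable groups under a strong conservativeness hypothesis, and determined the Krieger type under a growth hypothesis. We remove both hypotheses and allow arbitrary base spaces. For every countable group, a nonsingular Bernoulli action whose marginals satisfy a lower bound is either dissipative or weakly mixing. Under a two-sided bound, the type theorems hold for every nondissipative action. Some bound is necessary: we construct a conservative, nonergodic Bernoulli action on two symbols.

## 1. Introduction

Let $G$ be a countably infinite group. Let $(\mu_h)_{h\in G}$ be equivalent probability measures, not point masses, on a standard Borel space $X_0$. Put $m_h=d\mu_h/d\mu_e$ and $\ell_h=\log m_h$. By Kakutani's theorem [Ka], the Bernoulli action
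$$G\curvearrowright (X,\mu)=\prod_{h\in G}(X_0,\mu_h),\qquad (gx)_h=x_{g^{-1}h},$$
is nonsingular exactly when $\sum_h\|\sqrt{m_{gh}}-\sqrt{m_h}\|_2^2<\infty$ for every $g$. We always assume this. Write
$$\omega(g,x)=\frac{d(g^{-1}\mu)}{d\mu}(x)=\prod_h\frac{m_{gh}(x_h)}{m_h(x_h)},\qquad \alpha=\log\omega .$$
The action is *conservative* if $\sum_g\omega(g,x)=\infty$ a.e., and *dissipative* if this sum is finite a.e. It is *weakly mixing* if its product with every ergodic probability measure preserving (pmp) action is ergodic. It has *stable type III$_1$* if all these products have type III$_1$.

We use two conditions on the marginals. The second implies the first.

**(D)** $\inf_h m_h(u)>0$ for a.e. $u\in X_0$.

**(B)** $\sup_h|\ell_h(u)|<\infty$ for a.e. $u\in X_0$.

For $X_0=\{0,1\}$, both say that $\mu_h(0)\in[\delta,1-\delta]$ for all $h$ and some $\delta>0$.

### Previous results

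For amenable $G$ and two symbols, conservativeness and (B) imply weak mixing, by work of Kosloff [Ko] and Danilenko [D]. Björklund, Kosloff and Vaes [BKV] removed (B) for abelian groups. The general results for nonamenable groups assume more than conservativeness.

* For two symbols, [BKV, Theorem A] proves weak mixing under (B) and *strong conservativeness*. The type is determined in [BKV, Theorem C] under the hypothesis
$$\sum_g\exp(-4\kappa\|c_g\|_2^2)=\infty\quad\text{for some }\kappa>\delta^{-1}(1-\delta)^{-1},$$
where $c_g(h)=\mu_h(0)-\mu_{g^{-1}h}(0)$.
* Berendschot and Vaes [BV] treat arbitrary base spaces under (B). For nonamenable groups, their Theorem C assumes
$$\limsup_{s\to\infty}s^{-1}\log|\{g:C(g^{\pm1})\le s\}|>6,\qquad C(g)=\tfrac12\log\int\omega(g,x)^{-1}d\mu(x).$$
* Berendschot [Be, Theorem A] considers the marginals $(1-t)\nu+t\mu_h$ with $\nu\sim\mu_e$. He finds $t_1\in[0,1]$ such that the action is weakly mixing for $t<t_1$ and dissipative for $t>t_1$. That theorem does not cover $t=t_1$.

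### New results

**Theorem A.** *For every countably infinite group, a nonsingular Bernoulli action satisfying (D) is either dissipative or weakly mixing.*

This removes both the extra recurrence hypotheses and the upper bound in (B). It also gives the dichotomy at Berendschot's critical parameter whenever $t_1<1$.

A set $W\subset G$ is *almost invariant* if every $gW\triangle W$ is finite. The group has *one end* if all such sets are finite or cofinite. When $X_0$ is finite, we assume that all its points have positive mass. We then call $\mu$ *piecewise constant* if $h\mapsto\mu_h$ takes finitely many values and its level sets are infinite and almost invariant.

**Theorem B.** *Assume (B), and that the action is not dissipative. If $\mu\sim\nu^G$ for some probability measure $\nu$, the type is II$_1$. Otherwise the following hold.*

1. *If $G$ is nonamenable, or if $\sup_h\|\ell_h\|_\infty<\infty$, the type is III$_\lambda$ for some $\lambda\in(0,1]$.*
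2. *If $G$ has one end, and either $G$ is nonamenable or $X_0$ is finite, the action has stable type III$_1$.*
3. *Let $X_0$ be finite. If $\mu$ is not equivalent to a piecewise constant product measure, the action has stable type III$_1$. If $\mu$ is piecewise constant, the values of the locally constant functions $\alpha(g,\cdot)$ generate a closed subgroup $\mathbb R$ or $\mathbb Z\log\lambda$, with $0<\lambda<1$. The type is III$_1$ or III$_\lambda$ accordingly.*

For amenable groups, results of this kind are in [BKV, BV]. The new content of Theorem B is that nonamenable groups need no growth hypothesis.

**Theorem C.** *The free group $\mathbb F_\infty$ has an essentially free, nonsingular Bernoulli action on $\{0,1\}^{\mathbb F_\infty}$ that is conservative and not ergodic.*

So (D) cannot be dropped from Theorem A, and the abelian dichotomy of [BKV] does not extend to all groups.

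### Method

We write $\mu$ as the result of adding a little noise to another product measure $\mu^\varepsilon$. If some $\mu^\varepsilon$ is conservative, the noise makes the associated ergodic averages insensitive to single coordinates. This use of noise comes from [KS, Be], and from [AIM] in the Gaussian case.

The new observation is that the other alternative is just as useful. If every $\mu^\varepsilon$ is dissipative, we can average over whole orbits with the weights $\omega^\varepsilon(g,x)$. These averages are again insensitive to single coordinates. They spread out as $\varepsilon\to0$ because $\mu$ is conservative. In both cases a Hopf argument in the style of [Ko, D, BKV] applies.

Identities between measurable functions are understood almost everywhere.

## 2. Averaging kernels

**Lemma 2.1.** *Under (D), the action is conservative or dissipative.*

*Proof.* Fix $h$ and write $\omega(g,x)=w_g\,m_{gh}(x_h)/m_h(x_h)$, where $w_g$ depends only on the other coordinates. If $\sum_g w_g=\infty$, then (D) gives $\sum_g\omega(g,x)=\infty$ for a.e. $x_h$. If $\sum_gw_g<\infty$, then $\sum_g\omega(g,x)$ is $\mu_h$-integrable in $x_h$. So divergence does not depend on any single coordinate, and Kolmogorov's zero–one law applies. ∎

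A *reversible kernel* is a measurable map $p:X\times G\to[0,1]$ with
$$\sum_gp(x,g)=1,\qquad p(x,g)=\omega(g,x)\,p(gx,g^{-1}).$$
Choose $x$ with law $\mu$, and then $g$ with law $p(x,\cdot)$. The second identity says that $(x,g)$ and $(gx,g^{-1})$ have the same law. In particular, $gx$ has law $\mu$. Put
$$c(p)=\int\sum_gp(x,g)^2\,d\mu(x).$$
For $k\in G$ and $\theta>0$ we have
$$p(x,g)\le\omega(g,x),\qquad \mathbb P(g=k)\le c(p)^{1/2},\qquad \mathbb P(p(x,g)>\theta)\le c(p)/\theta. \tag{2.1}$$

**Lemma 2.2.** *(a) For a dissipative action, $p(x,g)=\omega(g,x)/\sum_k\omega(k,x)$ is a reversible kernel, and $c(p)=\int(\sum_k\omega(k,x))^{-1}d\mu$.*

*(b) A conservative action has reversible kernels $p_n$ with $c(p_n)\to0$.*

*Proof.* (a) The cocycle identity gives reversibility and $p(x,g)=p(gx,e)$. Hence $c(p)=\mathbb E\,p(gx,e)=\int p(x,e)\,d\mu$.

(b) Let $\zeta$ be a symmetric probability measure on $G$ of full support. Put $q(x,g)=\zeta(g)\min(1,\omega(g,x))$ for $g\ne e$, and put the remaining mass at $e$. This is a reversible kernel.

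For fixed $x$, consider the Markov chain on $G$ that moves from $k$ to $gk$ with probability $q(kx,g)$. It is irreducible and reversible for the infinite measure $k\mapsto\omega(k,x)$. So it is not positive recurrent, and its return probabilities tend to $0$.

Start the chain at $e$, and let $p_n(x,\cdot)$ be its law at an independent geometric time in $\{0,1,\dots\}$ of mean $n$. Then $p_n$ is reversible and $p_n(x,e)\to0$. The strong Markov property at the first visit to $g$ gives $p_n(x,g)\le p_n(gx,e)$. Thus $c(p_n)\le\int p_n(x,e)\,d\mu\to0$. ∎

For densities $m,m'$, put $\chi(m,m')=\int (m-m')^2/(m+m')\,d\mu_e$. This lies between $\|\sqrt m-\sqrt{m'}\|_2^2$ and twice that quantity.

**Proposition 2.3.** *Assume (D) and conservativeness. For $0<\varepsilon\le1/2$, let $m_h^\varepsilon$ be probability densities such that, for some constant $C$,*
$$\tfrac12m_h\le m^\varepsilon_h\le2m_h,\qquad \lim_{\varepsilon\to0}m_h^\varepsilon=m_h\ \text{pointwise},\qquad\chi(m_h^\varepsilon,m_k^\varepsilon)\le C\chi(m_h,m_k).$$
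*Put $\mu^\varepsilon=\prod_h (m_h^\varepsilon\mu_e)$. Then there are $\varepsilon_n$ and reversible kernels $p_n'$ for $\mu^{\varepsilon_n}$ with $c(p_n')\to0$, such that one of the following holds.*

*(I) The sequence $\varepsilon_n$ is constant.*

*(II) Each $\mu^{\varepsilon_n}$ is dissipative, and $p_n'$ is its kernel from Lemma 2.2(a).*

*Proof.* Each $\mu^\varepsilon$ is nonsingular by Kakutani's theorem, and satisfies (D). If one of them is conservative, Lemma 2.2(b) gives (I). Otherwise they are all dissipative, by Lemma 2.1.

Fix a finite set $K\subset G$ containing $e$. We claim that the law of $(\omega^\varepsilon(k,\cdot))_{k\in K}$ under $\mu^\varepsilon$ converges weakly to the law of $(\omega(k,\cdot))_{k\in K}$ under $\mu$. This is clear for the partial products over any finite set $V$ of coordinates. The product $R$ of the remaining factors of $\omega^\varepsilon(k,\cdot)$ satisfies
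$$\int(\sqrt R-1)^2d\mu^\varepsilon=2-2\prod_{h\notin V}\int\sqrt{m^\varepsilon_{kh}m^\varepsilon_h}\,d\mu_e\le C\sum_{h\notin V}\chi(m_{kh},m_h).$$
This is small for large $V$, uniformly in $\varepsilon$, which proves the claim.

By Lemma 2.2(a), the corresponding kernels satisfy
$$\limsup_{\varepsilon\to0}c(p'_\varepsilon)\le\int\Big(\sum_{k\in K}\omega(k,x)\Big)^{-1}d\mu(x).$$
By conservativeness, the right side tends to $0$ as $K\uparrow G$. ∎

In both applications there will be a *noise*: a Markov kernel on $X_0$, independent of $h$, that sends $m_h^\varepsilon\mu_e$ to $\mu_h$. Choose $x'$ with law $\mu^{\varepsilon_n}$ and $g$ with law $p_n'(x',\cdot)$. Obtain $x$ by applying the noise independently to each coordinate of $x'$. Then $x$ has law $\mu$. Since the noise commutes with $G$, the triples $(x',x,g)$ and $(gx',gx,g^{-1})$ have the same law. Hence
$$p_n(x,g)=\mathbb E[p_n'(x',g)\mid x] \tag{2.2}$$
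is a reversible kernel for $\mu$. By Jensen's inequality, $c(p_n)\le c(p_n')\to0$.

## 3. Proof of Theorem A

By Lemma 2.1 we may assume conservativeness. Put
$$m_*=\inf_hm_h\in(0,1],\qquad b=\int m_*\,d\mu_e,\qquad\nu=b^{-1}m_*\mu_e,\qquad m_h^\varepsilon=\frac{m_h-\varepsilon m_*}{1-\varepsilon b}.$$
Proposition 2.3 applies with $C=4$. The noise replaces a coordinate, with probability $\varepsilon b$, by an independent sample from $\nu$. Let $\mathbb P_n$ be the law of $(x',x,g)$ described above.

**Claim.** There are laws $\mathbb Q_n$ for $(x,g)$ with the following properties.

1. The variable $x_e$ has law $\nu$ and is independent of $(g,(x_h)_{h\ne e})$. The family $(x_h)_{h\ne e}$ has law $\prod_{h\ne e}\mu_h$.
2. For every $\eta>0$ there is $\eta'>0$ such that, for all $n$ and all $E\subset X\times G$, the bound $\mathbb P_n(E)<\eta'$ implies $\mathbb Q_n(E)<\eta$.

In case (I), condition $\mathbb P_n$ on the event that coordinate $e$ is replaced. This event has the fixed probability $\varepsilon b$, and both properties follow.

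In case (II), write $\varepsilon=\varepsilon_n$ and $x'=(u,y)$ with $u=x'_e$. Put
$$w_g(y)=\prod_{h\ne e}\frac{m^\varepsilon_{gh}(y_h)}{m^\varepsilon_h(y_h)},\qquad w(y)=\sum_kw_k(y),\qquad N(u,y)=\sum_km_k^\varepsilon(u)w_k(y).$$
Then $p_n'(x',g)=m_g^\varepsilon(u)w_g(y)/N(u,y)$. Dissipativity gives $N<\infty$, and $N\ge m_*(u)w/2$ gives $w<\infty$.

Define $\mathbb Q_n$ as follows. Choose $y$ as before, choose $g$ with probability $w_g(y)/w(y)$, and apply the noise to $y$. Independently, choose $x_e=u$ with law $\nu$. Property 1 holds.

The restriction of $\mathbb P_n$ to the event that coordinate $e$ is not replaced has density at least
$$\frac b8\,m_*(u)\,\frac{w(y)}{N(u,y)}$$
with respect to $\mathbb Q_n$. Also $\int N(u,y)\,d\nu(u)\le w(y)/b$. Hence, for every $L>0$,
$$\mathbb Q_n(E)\le\frac{8L^2}{b}\,\mathbb P_n(E)+\nu(m_*<1/L)+\frac1{bL}.$$
This proves the claim.

Now let $G\curvearrowright Y$ be ergodic and pmp, and let $F\in L^\infty(X\times Y)$ be invariant. The map $f(x)=F(x,\cdot)\in L^2(Y)$ is equivariant for the isometric action on $L^2(Y)$.

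Fix $\eta>0$. Choose $f_0$ depending on a finite set $V$ of coordinates, with $\mu(\|f-f_0\|>\eta)<\eta'/2$. By (2.1), for large $n$ the event
$$E=\{g\in V\}\cup\{\|f(gx)-f_0(gx)\|>\eta\}$$
has $\mathbb P_n(E)<\eta'$. So $\mathbb Q_n(E)<\eta$.

Under $\mathbb Q_n$, let $\tilde x$ be $x$ with coordinate $e$ resampled from $\nu$. Then $(\tilde x,g)$ also has law $\mathbb Q_n$. The points $gx$ and $g\tilde x$ differ only at coordinate $g$. Therefore, with probability at least $1-2\eta$,
$$\|f(x)-f(\tilde x)\|=\|f(gx)-f(g\tilde x)\|\le2\eta.$$
The law of $(x,\tilde x)$ does not depend on $n$ or $\eta$, and $\nu\sim\mu_e$. So $f$ does not depend on $x_e$. By equivariance it depends on no single coordinate, so it is constant. Ergodicity of $Y$ now makes $F$ constant. ∎

## 4. The Maharam extension

In Sections 4 and 5 we assume (B) and conservativeness. The Maharam extension is the action $g(x,t)=(gx,t+\alpha(g,x))$ on $Z=X\times\mathbb R$. We give $Z$ the probability measure $\tilde\mu=\mu\times\kappa(t)dt$, where $\kappa(t)=e^{-|t|}/2$.

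Let $\sigma$ be a $\mu_e$-preserving involution of $X_0$. For finite $S\subset G$, let $\sigma_S$ apply $\sigma$ to the coordinates in $S$, and write $\sigma_h=\sigma_{\{h\}}$. Put
$$r_h=\ell_h\circ\sigma-\ell_h,\qquad\beta=\sup_h|r_h|<\infty.$$
Then $r_h\circ\sigma=-r_h$ and $\beta\circ\sigma=\beta$. Moreover,
$$g\sigma_h=\sigma_{gh}g,\qquad \alpha(g,\sigma_hx)=\alpha(g,x)+r_{gh}(x_h)-r_h(x_h). \tag{4.1}$$

**Lemma 4.1.** *There are a constant $C$ and reversible kernels $p_n$ with $c(p_n)\to0$ and*
$$p_n(\sigma_hx,g)\le Ce^{2\beta(x_h)}p_n(x,g)\qquad\text{for all }n,g,h.$$

*Proof.* Put $\delta=e^{-\beta}$ and
$$m_h^\varepsilon=m_h+\varepsilon\delta\,(m_h-m_h\circ\sigma).$$
These are probability densities, with $|m_h^\varepsilon-m_h|\le\varepsilon m_h$. For $D=m_h-m_k$ and $N=m_h+m_k$ we have $N\ge\delta\, N\circ\sigma$. Thus
$$\frac{(m_h^\varepsilon-m_k^\varepsilon)^2}{m_h^\varepsilon+m_k^\varepsilon}\le\frac{9D^2+\delta^2(D\circ\sigma)^2}{N}\le 9\frac{D^2}N+\frac{D^2}N\circ\sigma .$$
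So Proposition 2.3 applies.

The noise sends $u$ to $\sigma u$ with probability $\theta(u)$, where $\theta=\varepsilon\delta/(1+2\varepsilon\delta)$. Indeed, $(1-\theta)m_h^\varepsilon+\theta\, m_h^\varepsilon\circ\sigma=m_h$. Define $p_n$ by (2.2).

Given $x$, the coordinates of $x'$ are independent. With $u=x_h$, the coordinate $x'_h$ equals $u$ or $\sigma u$, with respective probabilities
$$(1-\theta(u))\frac{m_h^\varepsilon(u)}{m_h(u)},\qquad\theta(u)\frac{m_h^\varepsilon(\sigma u)}{m_h(u)}.$$
Both are at least $\varepsilon\delta(u)^2/4$. It follows that $p_n(x,g)$ and $p_n(\sigma_hx,g)$ are convex combinations of the same two numbers $A_0,A_1$, with all coefficients at least $\varepsilon\delta(u)^2/4$. Here $A_i$ is the conditional average of $p_n'(x',g)$ over the other coordinates, with $x_h'=\sigma^iu$.

In case (I), the lemma follows with $C=4/\varepsilon$. In case (II), every ratio $m_k^\varepsilon(\sigma u)/m_k^\varepsilon(u)$ lies in $[\delta(u)/3,3/\delta(u)]$. So applying $\sigma_h$ changes $p'_n$ by a factor of at most $9\delta(u)^{-2}$. The same bound holds for the ratio of $A_0$ and $A_1$, and the lemma follows with $C=9$. ∎

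We lift these kernels to $Z$ by taking one step and then a conditionally independent step back. Compare [BKV, Lemma 4.1].

**Lemma 4.2.** *There are probability kernels $Q_n$ from $Z$ to $G$ with the following properties. Choose $z=(x,t)$ with law $\tilde\mu$, and then $a$ with law $Q_n(z,\cdot)$.*

*(a) The point $az$ has law $\tilde\mu$.*

*(b) If $\beta(x_h)\le L$ and $|t-t'|\le L$, then $Q_n((\sigma_hx,t'),a)\le C_L\,Q_n((x,t),a)$, with $C_L$ independent of $n$.*

*(c) For every invariant set $A\subset X$ and every finite $K\subset G$,*
$$\liminf_n\mathbb P(x\in A,\ a\notin K)\ge\mu(A)/2 .$$

*Proof.* For $z_1=(x_1,t_1)$ put
$$w(z_1,g)=p_n(x_1,g)\,\kappa(t_1+\alpha(g,x_1)),\qquad\pi(z_1,g)=\frac{w(z_1,g)}{\sum_kw(z_1,k)}.$$
Choose $(z_1,g,g')$ with the probability law $w(z_1,g)\pi(z_1,g')\,d\mu(x_1)\,dt_1$, which is symmetric in $g$ and $g'$. Put $z=gz_1$ and $a=g'g^{-1}$.

The variable $t=t_1+\alpha(g,x_1)$ has density $\kappa$ and is independent of $(x_1,g)$. So $z$ has law $\tilde\mu$. By symmetry, so does $az=g'z_1$. This proves (a).

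By reversibility, the conditional law of $g^{-1}$ given $z$ is $p_n(x,\cdot)$. The conditional law of $a$ is therefore
$$Q_n(z,a)=\sum_kp_n(x,k)\,\pi(kz,ak^{-1}).$$
Note that $w(kz,g')=p_n(kx,g')\kappa(t+\alpha(g'k,x))$. Replace $(x,t)$ by $(\sigma_hx,t')$. By Lemma 4.1, (4.1) and the fact that $\log\kappa$ is 1-Lipschitz, all the numbers $p_n(x,k)$ and $w(kz,g')$ change by factors bounded above and below in terms of $L$. This proves (b).

For (c), reversibility and the invariance of $A$ give
$$\mathbb P(x\in A,\ \alpha(g,x_1)\le0)\ge\mu(A)/2 .$$
Fix $\eta>0$. For each $a_0\in G$,
$$\mathbb P(a=a_0,\ \pi(z_1,g)\le\eta)\le\eta\int\sum_gw(z_1,a_0g)\,d\mu(x_1)\,dt_1=\eta.$$
It therefore suffices to prove that
$$\mathbb P(\alpha(g,x_1)\le0,\ \pi(z_1,g)>\eta)\to0. \tag{4.2}$$

Discard the events $|t|>L$ and $p_n(x_1,g)>\theta$. Their total probability is at most $e^{-L}+c(p_n)/\theta$. On the rest of the event in (4.2), we have $t_1\ge-L$ and, by (2.1),
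$$w(z_1,g)\le p_n(x_1,g)\le\min(\theta,e^{\alpha(g,x_1)})\le\min(\theta,e^{L-t_1}).$$
For each $z_1$, at most $1/\eta$ elements $g$ satisfy $\pi(z_1,g)>\eta$. So the probability in (4.2) is at most
$$e^{-L}+\frac{c(p_n)}\theta+\frac1\eta\int_{-L}^\infty\min(\theta,e^{L-t_1})\,dt_1.$$
Let $n\to\infty$, then $\theta\to0$, then $L\to\infty$. ∎

Fix an ergodic pmp action $G\curvearrowright Y$. Let $F$ be a $[0,1]$-valued function generating $L^\infty(Z\times Y)^G$. Let $M$ be the unit ball of $L^\infty(\mathbb R\times Y)$, with the $L^1$ metric $d$ for the weight $\kappa$. This is a Polish space on which $G$ acts isometrically through $Y$. Define
$$f:Z\to M,\qquad f(x,t)=F(x,t+\cdot\,,\cdot).$$
The map $f$ is equivariant and continuous in $t$. An equality $f(x,t)=f(x',t')$ remains true when the same number is added to $t$ and $t'$.

**Lemma 4.3.** *For a.e. $x$ there are real numbers $(\rho_h)_{h\in G}$ such that*
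$$f\Big(\sigma_Sx,\ \sum_{h\in S}(r_h(x_h)-\rho_h)\Big)=f(x,0)\qquad\text{for all finite }S\subset G. \tag{4.3}$$

*Proof.* By (4.1), if $(\rho_h)$ works for $x$, then $(\rho_{g^{-1}h})$ works for $gx$. So the set $A$ where the lemma fails is invariant. It is measurable because its complement is analytic. Suppose that $\mu(A)>0$.

For $z=(x,t)$ define
$$z^{S,a}=\Big(\sigma_Sx,\ t+\sum_{h\in S}(r_h-r_{ah})(x_h)\Big).$$
By (4.1),
$$a\,z^{S,a}=(\sigma_{aS}\,ax,\ t+\alpha(a,x)). \tag{4.4}$$
Let $Z(S,\eta)$ be the set of $z\in A\times\mathbb R$ for which some $a\in G$ satisfies
$$d(f(z^{S',a}),f(z))\le\eta\quad\text{for all }S'\subset S.$$
We claim that $\tilde\mu(Z(S,\eta))\ge\mu(A)/2$.

Fix $\gamma>0$, and choose $(z,a)$ as in Lemma 4.2. For large $L$, the event $\{\beta(x_h)\le L\text{ for all }h\in S\}$ has probability at least $1-\gamma$. Each involution $(z,a)\mapsto(z^{S',a},a)$ preserves this event. By Lemma 4.2(b), it changes the measure there by a factor bounded independently of $n$. By Lemma 4.2(a), the law of $az^{S',a}$ restricted to this event is thus at most $C'\tilde\mu$, with $C'$ independent of $n$.

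Give $X_0$ a compact metrizable topology generating its Borel structure, and give $Z$ a product metric. By Lusin's theorem, $f$ is uniformly continuous on compact sets of measure arbitrarily close to $1$. Choose one that, for every $n$, contains all the points $az^{S',a}$, $S'\subset S$, with probability at least $1-2\gamma$.

By (4.4), the distance between $az^{S',a}$ and $az$ tends to $0$, uniformly in $z$, as $a\to\infty$. Also
$$d(f(z^{S',a}),f(z))=d(f(az^{S',a}),f(az)).$$
Lemma 4.2(c) now gives $\tilde\mu(Z(S,\eta))\ge\mu(A)/2-2\gamma$. This proves the claim.

Take $S_j\uparrow G$. The sets $Z(S_j,1/j)$ decrease, so their intersection has positive measure. Take $(x,t)$ in the intersection, with corresponding elements $a_j$. Since $|r_{a_jh}(x_h)|\le\beta(x_h)$, along a subsequence $r_{a_jh}(x_h)\to\rho_h$ for every $h$. Continuity in $t$ gives (4.3), contradicting $x\in A$. ∎

Let
$$P=\{p\in\mathbb R:F(x,t+p,y)=F(x,t,y)\text{ a.e.}\}.$$
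This closed subgroup is the kernel of the associated flow of the ergodic action on $X\times Y$. That action has type III$_1$ exactly when $P=\mathbb R$. It has type III$_\lambda$, $0<\lambda<1$, exactly when $P=\mathbb Z\log\lambda$. See [BKV, §2.2].

The closed group $\{p:f(x,p)=f(x,0)\}$ is a $G$-invariant function of $x$. The event that it meets a given compact rational interval is measurable, so it is trivial by Theorem A. Hence
$$\{p:f(x,p)=f(x,0)\}=P\quad\text{for a.e. }x. \tag{4.5}$$

Write $x^{h\leftarrow v}$ for $x$ with coordinate $h$ replaced by $v$.

**Proposition 4.4.** *There is a measurable $\varphi:X_0\to\mathbb R$ such that, with*
$$\Delta_h(u,v)=\ell_h(v)-\ell_h(u)-\varphi(v)+\varphi(u),$$
*we have $f(x^{h\leftarrow v},\Delta_h(x_h,v))=f(x,0)$ for all $h$ and a.e. $(x,v)$.*

*Proof.* Consider the base $X_0\times X_0$, the marginals $\mu_h\times\mu_e$, and the involution $\sigma(u,v)=(v,u)$. This Bernoulli action satisfies (B) and has the same cocycle $\omega$. Apply Lemma 4.3 to it and to the pullback of $f$. The proof of that lemma used only the three properties of $f$ stated just before it.

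For $S=\{h\}$, identity (4.3) reads
$$f(x^{h\leftarrow v_h},\ \ell_h(v_h)-\ell_h(x_h)-\rho_h)=f(x,0).$$
By (4.5), this determines a unique class $\rho_h(x,v_h)\in\mathbb R/P$. It is measurable because its graph is Borel.

For $k\ne h$, compare (4.3) for $S=\{k\}$ and $S=\{h,k\}$. This gives
$$\rho_h(x^{k\leftarrow v_k},v_h)=\rho_h(x,v_h).$$
By the zero–one law, $\rho_h(x,v)$ depends only on $(x_h,v)$. Equivariance gives $\rho_{gh}(gx,v)=\rho_h(x,v)$. So $\rho_h(x,v)=\rho(x_h,v)$ for a single function $\rho$.

Replacing one coordinate twice and using uniqueness gives $\rho(u,v)+\rho(v,w)=\rho(u,w)$ a.e. Let $\varphi$ be a measurable lift of $\rho(u_0,\cdot)$ for a generic $u_0$. ∎

## 5. Proof of Theorem B

Proposition 4.4 reduces the problem to sums of independent random variables, as in [BV]. The next lemma is of the type proved by Orey [O]. We give a direct proof by the classical reflection coupling.

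**Lemma 5.1.** *Let $U_L=\{u:|\varphi(u)|\le L,\ \sup_h|\ell_h(u)|\le L\}$. For every $L$,*
$$\sum_h\iint_{U_L\times U_L}\operatorname{dist}(\Delta_h(u,v),P)^2\,d\mu_e(u)\,d\mu_e(v)<\infty. \tag{5.1}$$
*In particular, $\operatorname{dist}(\Delta_h(u,v),P)\to0$ as $h\to\infty$, for a.e. $(u,v)$.*

*Proof.* Suppose the sum diverges. Then $P$ is discrete. On $U_L\times U_L$ we have $|\Delta_h|\le4L$, and on $U_L$ we have $m_h\ge e^{-L}$. Consider the symmetric measure $\sum_h(\Delta_h)_*(\mu_h\times\mu_h)$. By compactness, there is $r\ge0$ such that $\operatorname{dist}(\cdot,P)^2$ has infinite integral over every neighbourhood of $r$ for this measure.

If $r\notin P$, put $r_0=r$. Otherwise choose any positive $r_0\notin P$. Fix $0<\eta<\operatorname{dist}(r_0,P)$ and define an odd function $\xi$ as follows.

* If $r\notin P$, put $\xi(s)=s$ when $||s|-r|<\eta$, and $\xi(s)=0$ otherwise.
* If $r\in P$, put $\xi(s)=s-p$ when $|s-p|<\eta$ for some $p\in P$, and $\xi(s)=0$ otherwise.

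Enumerate $G=\{h_1,h_2,\dots\}$. Let $x,x'$ be independent with law $\mu$. The variables $\xi_j=\xi(\Delta_{h_j}(x_{h_j},x'_{h_j}))$ are independent, symmetric and uniformly bounded, and their variances have infinite sum. Their partial sums are therefore a.s. unbounded.

Given $n$, let $N\ge n$ be the first index at which $s=\xi_n+\dots+\xi_N$ satisfies $|s|>r_0-\eta$. In both cases, $||s|-r_0|\le\eta$.

Exchange $x_{h_j}$ and $x'_{h_j}$ for all $j\in[n,N]$ with $\xi_j\ne0$. This changes the signs of $\xi_n,\dots,\xi_N$, so it preserves $N$ and the set of exchanged indices. Hence it preserves $\mu\times\mu$.

The new first component $\tilde x$ has law $\mu$ and agrees with $x$ at $h_1,\dots,h_{n-1}$. So $d(f(\tilde x,0),f(x,0))\to0$ in probability as $n\to\infty$. Proposition 4.4 and (4.5) give $f(\tilde x,0)=f(x,-s)$. By continuity and compactness, $P$ contains a point $p$ with $||p|-r_0|\le\eta$. This contradicts the choice of $\eta$. ∎

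We will use the following consequence of Kakutani's theorem. If $\nu=e^\psi\mu_e$ is a probability measure, then
$$\sum_h\operatorname{dist}_{L^2(\mu_e)}\big(\sqrt{m_h},\,\mathbb Re^{\psi/2}\big)^2<\infty\quad\Longrightarrow\quad\mu\sim\nu^G. \tag{5.2}$$
Indeed, the summand is $1-\langle\sqrt{m_h},e^{\psi/2}\rangle^2\ge1-\langle\sqrt{m_h},e^{\psi/2}\rangle$.

**Lemma 5.2.** *Suppose that $G$ is nonamenable and that $\ell_h(v)-\ell_h(u)$ converges as $h\to\infty$, for a.e. $(u,v)$. Then $\mu\sim\nu^G$ for some $\nu$.*

*Proof.* Fix a generic $u$ and call the limit $\psi(v)$. By (B), every sequence $h\to\infty$ has a subsequence along which $m_h$ converges a.e. to a positive multiple of $e^\psi$. By Fatou's lemma $e^\psi$ is integrable, and we normalize its integral to be $1$.

A bounded sequence in $L^2$ that converges a.e. converges weakly. So for every real $\xi\perp e^{\psi/2}$, the function $q(h)=\langle\sqrt{m_h},\xi\rangle$ vanishes at infinity.

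Nonamenability gives a finite $K\subset G$ and a constant $C$ such that
$$\sum_hq(h)^2\le C\sum_{g\in K}\sum_h(q(gh)-q(h))^2$$
for finitely supported $q$. Applying this to $(|q|-\eta)_+$ and letting $\eta\to0$ extends it to all $q$ vanishing at infinity. Sum over an orthonormal basis of $(e^{\psi/2})^\perp$. The series in (5.2) is then at most $C\sum_{g\in K}\sum_h\|\sqrt{m_{gh}}-\sqrt{m_h}\|_2^2<\infty$. ∎

*Proof of Theorem B.* If $\mu\sim\nu^G$, the type is clearly II$_1$. Assume there is no such $\nu$.

**Part 1.** Take $Y$ to be a point, and suppose that $P=\{0\}$. Then $\Delta_h\to0$ a.e. For nonamenable $G$, this contradicts Lemma 5.2.

If the $\ell_h$ are uniformly bounded, then $\varphi$ is essentially bounded, so (5.1) holds with $U_L=X_0$. Thus $\sum_h\|\ell_h-\varphi-t_h\|_2^2<\infty$, where $t_h$ is the mean of $\ell_h-\varphi$. The exponential is Lipschitz on bounded sets, so (5.2) gives a contradiction. Hence $P\ne\{0\}$.

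**Parts 2 and 3.** Suppose the stable type is not III$_1$, and choose $Y$ for which $P$ is discrete. For a.e. $(u,v)$, the bounded function $q(h)=\ell_h(v)-\ell_h(u)$ has two properties as $h\to\infty$:

* its distance from $\varphi(v)-\varphi(u)+P$ tends to $0$, by Lemma 5.1;
* $q(gh)-q(h)\to0$ for each $g$, by Kakutani's condition and (B).

Round $q(h)$ to a nearest point $\bar q(h)$ of that coset. Then $\bar q$ takes finitely many values, and its level sets are almost invariant. If $G$ has one end, it follows that $q$ converges. For nonamenable $G$ this contradicts Lemma 5.2.

If $X_0$ is finite, fix $u$ and round for all $v$ simultaneously. The vector $(\ell_h(v)-\ell_h(u))_v$ determines $\mu_h$ smoothly, and the rounding errors are square summable by (5.1). So $\mu$ is equivalent to the product measure with the rounded marginals. Changing finitely many of them removes the finite level sets and makes this measure piecewise constant. If $G$ has one end, it has the form $\nu^G$, which is excluded. This proves part 2 and the first assertion of part 3.

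Finally, let $\mu$ be piecewise constant and let $Y$ be a point. Each $\alpha(g,x)$ is a finite sum. Let $\Lambda$ be the closed group generated by its values. Then $\Lambda\ne\{0\}$, since $\mu$ is not invariant. Functions of $t$ modulo $\Lambda$ are invariant, so $P\subset\Lambda$.

Each marginal occurs infinitely often, so (5.1) gives $\Delta_h(u,v)\in P$ for all $h,u,v$. By Proposition 4.4, $f(x,0)$ does not depend on $x$. Invariance then gives $\alpha(g,x)\in P$. Hence $P=\Lambda$. ∎

## 6. Proof of Theorem C

We construct an increasing sequence of dissipative actions. Each step adds recurrence and almost preserves a given invariant set.

For a nonsingular Bernoulli action of $H$ on $X=\{0,1\}^H$ and bounded $\xi,\zeta\ge0$, put
$$I_g(\xi,\zeta)=\int\xi(x)\zeta(gx)\sqrt{\omega(g,x)}\,d\mu(x),\qquad\Gamma=\sum_{g\in H}I_g,\qquad\Gamma^\circ=\sum_{g\ne e}I_g.$$
The forms $\Gamma$ and $\Gamma^\circ$ are symmetric. Call the action *admissible* if $\Gamma(1,1)<\infty$ and infinitely many coordinates are *fair*, meaning that $\mu_h(0)=1/2$.

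An admissible action is dissipative. It is also essentially free. Indeed, for $g\ne e$ there are infinitely many disjoint pairs $\{h,gh\}$ with $h$ fair, and the events $x_h=x_{gh}$ are independent of probability $1/2$.

**Lemma 6.1.** *Take an admissible action of $H$, an invariant set $B$, and $\eta\in(0,1)$. There are a nontrivial finitely generated free group $\mathbb F$ and an admissible action of $H'=H*\mathbb F$, with product measure $\mu'$ having the given marginals on $H$, such that:*

*(a) $\mu'_{gk}=\mu'_k$ for $g\in H$ and $k\in H'\setminus H$;*

*(b) some $H'$-invariant set $B'$ satisfies $\mu'(B\triangle B')<\eta$;*

*(c) with probability greater than $1-\eta$, some $g\in H'\setminus H$ satisfies $\omega'(g,x)\ge1$.*

Here sets and functions on $\{0,1\}^H$ are pulled back to $\{0,1\}^{H'}$.

*Proof.* **Step 1: choosing patterns.** Put $B_0=B$, $B_1=X\setminus B$, and $s=\sum_g\sqrt{\omega(g,\cdot)}\in L^1$.

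On almost every orbit, the weight $\omega$ attains its maximum at finitely many points. Choosing the least of these in a Borel order gives a fundamental domain $D$. For a.e. $x$, the unique $g_0$ with $g_0x\in D$ satisfies $\omega(g_0,x)\ge1$.

Choose $\gamma>0$ such that $\mu(HE)<\eta/2$ whenever $E\subset D$ and $\mu(E)<\gamma$. Then choose $L$ and $\theta\in(0,1/2)$ with
$$2\|s\|_1/L<\gamma/2,\qquad L\theta+2L^2\theta<\eta/4.$$

Approximate $D\cap B_0$ and $D\cap B_1$ by disjoint sets $C_0,C_1$ depending on finitely many coordinates. Put $C=C_0\cup C_1$, and define the measure
$$\tau(E)=\Gamma^\circ(1_{E\cap C},1_C)+\sum_{i=0,1}\int_{E\cap C_i\cap B_{1-i}}s\,d\mu .$$
Since $\Gamma^\circ(1_D,1_D)=0$ and $s\in L^1$, we can arrange that
$$\mu(D\triangle C)+2\tau(X)/\theta<\gamma/2.$$

Let $W$ consist of the coordinates used by $C_0,C_1$ and one further fair coordinate. For $u\in\{0,1\}^W$, let $[u]$ be its cylinder, and let $u^*$ be $u$ with that extra coordinate flipped. Then $\mu[u]=\mu[u^*]$, and $[u]\subset C_i$ if and only if $[u^*]\subset C_i$.

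Let $U$ be the set of $u$ with $[u]\subset C$ such that both $v=u$ and $v=u^*$ satisfy
$$\tau[v]\le\theta\mu[v],\qquad\int_{[v]}s\,d\mu\le L\mu[v]. \tag{6.1}$$
Markov's inequality gives
$$\mu\Big(D\setminus\bigcup_{u\in U}[u]\Big)<\gamma. \tag{6.2}$$
In particular, $U$ is nonempty.

**Step 2: the new action.** Let $\mathbb F=\langle a_u\ (u\in U)\mid a_{u^*}=a_u^{-1}\rangle$. For small $\varepsilon>0$, let $\mu^u$ be the product measure on $X$ that agrees with $\mu$ outside $W$ and gives the symbol $u_h$ probability $1-\varepsilon$ at each $h\in W$. Put $\xi_u=(d\mu^u/d\mu)^{1/2}$. As $\varepsilon\to0$,
$$\xi_u\to\mu[u]^{-1/2}1_{[u]}\quad\text{uniformly}.$$

The reduced expression of any $k\in H'\setminus H$ ends in $a_uh$, for unique $u\in U$ and $h\in H$. Put $\mu'_k=\mu^u_h$. Then (a) holds. Left multiplication by $a_u$ changes marginals only on $W\cup a_u^{-1}W$. So the action is nonsingular.

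Each $g\in H'\setminus H$ has a unique expression
$$g=g_na_{u_n}g_{n-1}\cdots a_{u_1}g_0,$$
with $n\ge1$, $g_i\in H$, and $g_i\ne e$ whenever $u_{i+1}=u_i^*$. Put $k_0=e$, $k_i=a_{u_i}g_{i-1}\cdots a_{u_1}g_0$, and $y^i=(k_ix)|_H$. The $y^i$ use the distinct cosets $k_i^{-1}H$. They are independent, with laws $\mu,\mu^{u_1^*},\dots,\mu^{u_n^*}$.

If $k$ lies outside these cosets, its last letter $a_u$ survives in $gk$, so $\mu'_{gk}=\mu'_k$. The marginal at $gk_i^{-1}h$ is $\mu^{u_{i+1}}_{g_ih}$ for $i<n$, and $\mu_{g_nh}$ for $i=n$. Therefore
$$\omega'(g,x)=\prod_{i=0}^n\omega(g_i,y^i)\ \prod_{i=1}^n\frac{\xi_{u_i}(g_{i-1}y^{i-1})^2}{\xi_{u_i^*}(y^i)^2}. \tag{6.3}$$
Also $(gx)|_H=g_ny^n$. So for functions $\xi,\zeta$ on $X$,
$$I'_g(\xi,\zeta)=I_{g_0}(\xi,\xi_{u_1})\,I_{g_1}(\xi_{u_1^*},\xi_{u_2})\cdots I_{g_n}(\xi_{u_n^*},\zeta).$$

Define vectors and a symmetric matrix, indexed by $U$, by
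$$b_\xi(u)=\Gamma(\xi,\xi_u),\qquad T(v,u)=\Gamma^\circ(\xi_v,\xi_u)+1_{v\ne u}I_e(\xi_v,\xi_u).$$
Let $J$ be the permutation matrix of $u\mapsto u^*$. Summing over $g$ gives
$$\Gamma'(\xi,\zeta)=\Gamma(\xi,\zeta)+\sum_{n\ge1}\langle b_\xi,(JT)^{n-1}Jb_\zeta\rangle. \tag{6.4}$$

**Step 3: estimates.** These finite vectors and matrices converge as $\varepsilon\to0$. In the limit, (6.1) gives
$$\sum_uT(v,u)\sqrt{\mu[u]}\le\theta\sqrt{\mu[v]}.$$
By the Schur test, $\|T\|\le\theta$.

Write $b_i=b_{1_{B_i}}$. Since $B_i$ is invariant, $b_i(u)=\int_{B_i}\xi_u s\,d\mu$. In the limit, (6.1) gives $b_i(u)\le L\sqrt{\mu[u]}$ for all $u$, and $b_i(u)\le\theta\sqrt{\mu[u]}$ when $[u]\subset C_{1-i}$. Hence
$$\|b_i\|\le L,\qquad\langle b_0,Jb_1\rangle\le L\theta.$$
Moreover $\Gamma(1_{B_0},1_{B_1})=0$. By (6.4) and the choice of $\theta$, for small $\varepsilon>0$,
$$\Gamma'(1,1)<\infty,\qquad\Gamma'(1_{B_0},1_{B_1})<\eta/4 .$$
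So the new action is admissible.

Its conditional expectation onto the invariant functions is
$$\mathcal E\xi(x)=\frac{\sum_g\omega'(g,x)\xi(gx)}{\sum_g\omega'(g,x)}.$$
The coefficient of $\xi(gx)$ is at most $\min(1,\omega'(g,x))\le\sqrt{\omega'(g,x)}$. Thus
$$\|1_B-\mathcal E1_B\|_2^2=\int_{B_0}\mathcal E1_{B_1}\,d\mu'<\eta/4.$$
The set $B'=\{\mathcal E1_B>1/2\}$ satisfies (b).

By (6.2), with probability greater than $1-\eta/2$ there are $g_0\in H$ and $u\in U$, determined by $y^0=x|_H$, with $g_0y^0\in D\cap[u]$. Take $g=a_ug_0$. Conditionally on $y^0$, the point $y^1$ lies in $[u^*]$ with probability $(1-\varepsilon)^{|W|}$. The value of $\xi_u$ on $[u]$ equals that of $\xi_{u^*}$ on $[u^*]$. On this event, (6.3) therefore gives $\omega'(g,x)=\omega(g_0,y^0)\ge1$. This proves (c) for small $\varepsilon$. ∎

*Proof of Theorem C.* Start with $H_0=\mathbb Z$, with $\mu_n(0)=1/2$ for $n\ge0$ and $\mu_n(0)=1/3$ for $n<0$. Then $I_n(1,1)=q^{|n|}$ for some $q<1$, so this action is admissible. It is dissipative and nonatomic, so it has an invariant set $B^{(0)}$ of measure $1/2$.

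Apply Lemma 6.1 repeatedly, with $\eta_n=2^{-n-3}$ for $n\ge0$. We obtain groups $H_n$ and $H_n$-invariant sets $B^{(n)}$. The group $G=\bigcup_nH_n$ is free of countably infinite rank, and the marginals define a product measure $\mu$ on $\{0,1\}^G$.

By (a), each $g\in H_n$ acts nonsingularly, with the same Radon–Nikodym derivative as at stage $n$. The action is essentially free because there are infinitely many fair coordinates. By (c) and the Borel–Cantelli lemma, a.e. $x$ has $\omega(g,x)\ge1$ for infinitely many $g$. So the action is conservative.

By (b), the sets $B^{(n)}$ converge in measure to a set of measure in $[1/4,3/4]$. This set is invariant under every $H_n$, and hence under $G$. So the action is not ergodic. ∎
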